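\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\g}{\mathfrak g}
\newcommand{\s}{\mathfrak s}
\newcommand{\ddb}{i\partial\bar\partial}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\End}{End}
\newcommand{\GL}{\mathrm{GL}}

\begin{document}

\title[Twisted bilinear forms and irreducible $G$-structures]{Twisted holomorphic bilinear forms and irreducible $G$-structures on K\"ahler manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

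\begin{abstract}
We show that a compact K\"ahler manifold of dimension at least $3$ with a nondegenerate holomorphic bilinear form valued in a line bundle is a quadric, a quotient of the Lie ball, or locally the product of a flat and a hyperk\"ahler manifold. No symmetry is required of the form. More generally, a compact K\"ahler manifold with an irreducible holomorphic $G$-structure, $G\neq\GL_n$, is K\"ahler--Einstein, the structure is parallel, and the metric is Ricci-flat or locally symmetric. This classifies holomorphic conformal structures on compact K\"ahler manifolds in every dimension $\geq3$.
\end{abstract}

\maketitle

\section{Introduction}

This paper is about compact K\"ahler manifolds whose tangent bundle is isomorphic to a twist of its dual by a line bundle. Istrati \cite{I} treated the case of a skew-symmetric isomorphism. She proved that in dimension greater than $2$ such a manifold is locally hyperk\"ahler, and that the twisted symplectic form is parallel for a Ricci-flat metric. A symmetric isomorphism is a holomorphic conformal structure, and for these only partial classifications were known. They cover surfaces and K\"ahler--Einstein manifolds \cite{KO2}, projective threefolds \cite{JR1}, and flat structures on projective manifolds \cite{JR2}.

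Both are instances of irreducible $G$-structures. Kobayashi and Ochiai \cite{KO1} studied those modelled on Hermitian symmetric spaces, assuming that a K\"ahler--Einstein metric exists. Hwang and Mok \cite{HM} classified irreducible $G$-structures on uniruled projective manifolds, and Biswas and McKay \cite{BM} described the K\"ahler manifolds with a Cartan geometry that contain a rational curve. The closest result that we know is due to McKay \cite{Mc}. For a projective manifold with a geometry modelled on an irreducible Hermitian symmetric space, he leaves two possibilities besides the K\"ahler--Einstein examples: an abelian scheme with base and fibres of positive dimension, up to a finite cover, or a counterexample to the abundance conjecture.

We prove that the conclusion of Istrati's theorem, namely the existence of a K\"ahler--Einstein metric for which the structure is parallel, holds for \emph{every} irreducible $G$-structure with $G\ne\GL_n$, and we describe the manifolds that occur. This is Theorem \ref{main}. In particular, neither of the two remaining possibilities arises for models of rank at least $2$. We assume neither projectivity nor flatness. We do not use abundance, a proof of which was recently announced in \cite{OA}. As a consequence, the skew-symmetry hypothesis can be dropped from Istrati's theorem, at the cost of adding quadrics and quotients of the Lie ball to the list (Theorem \ref{bilinear}). The K\"ahler hypothesis cannot be dropped (Remark \ref{nonK}).

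The proof goes as follows. In Section 2, the Atiyah class and known results on rational curves reduce the problem to showing that a nef canonical bundle is numerically trivial or big. For this we run the K\"ahler--Ricci flow, along which every holomorphic tensor stays bounded. If the model has a primitive cohomology class of positive degree, this bound and the mixed Hodge--Riemann relations exclude all intermediate numerical dimensions (Section 3). The only models without such a class are the quadrics of odd dimension. For them we extract from the flow a closed positive form, bound it by following null geodesics, and conclude with the Hodge index theorem (Section 4). Bilinear forms are treated in Section 5.

\medskip

We now fix the terminology. Manifolds are connected, $T$ and $\Omega$ are the holomorphic tangent and cotangent bundles of $M$, and $V=\CC^n$ with $n=\dim M\geq2$.

\begin{definition}
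Let $G\subset\GL(V)$ be an algebraic subgroup with Lie algebra $\g$. A \emph{$G$-structure} on $M$ is a holomorphic reduction of the frame bundle to $G$. It is \emph{irreducible} if $\g$ acts irreducibly on $V$. It is \emph{parallel} for a K\"ahler metric if the Levi-Civita connection preserves it.
\end{definition}

In the irreducible case $G$ is reductive, so by Chevalley's theorem it is the stabilizer of finitely many tensors. The structure is then given by holomorphic tensor fields, and it is parallel exactly when they are. If $G$ contains the scalars, these fields are sections of bundles $T^{\otimes a}\otimes\Omega^{\otimes a}$.

We will use Bochner's principle in the following form. On a compact K\"ahler--Einstein manifold, a holomorphic section of $T^{\otimes a}\otimes\Omega^{\otimes a}$, or of $\Omega\otimes\Omega\otimes L$ with $L^n\cong K_M^{-2}$, is parallel, because these bundles have zero mean curvature. If the metric is Ricci-flat, all holomorphic tensors are parallel.

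\begin{definition}
A \emph{model} is an irreducible compact Hermitian symmetric space $S$ of rank at least $2$. The Lie algebra of its automorphism group is graded, $\s=\s_{-1}\oplus\s_0\oplus\s_1$. We identify $\s_{-1}$ with $V$, $\s_1$ with $V^*$, and $\s_0$ with a subalgebra of $\mathfrak{gl}(V)$, which contains the scalars.
\end{definition}

For the quadric $S=Q_n$, $n\geq3$, we have $\s_0=\mathfrak{co}_n$, and the dual bounded symmetric domain is the Lie ball.

The \emph{prolongation} of $\g$ is $\g^{(1)}=(V^*\otimes\g)\cap(S^2V^*\otimes V)$. The \emph{trace} of $A\in\g^{(1)}$ is the linear form $x\mapsto\tr A(x,\cdot)$.

\begin{theorem}[Cartan, Kobayashi--Nagano \cite{KN}]\label{KN}
Let $\g\subsetneq\mathfrak{gl}(V)$ be irreducible with $\g^{(1)}\neq0$. Then one of the following holds.
\begin{enumerate}
\item $\g$ is $\mathfrak{sl}(V)$, $\mathfrak{sp}(V)$ or $\mathfrak{csp}(V)$, and the trace vanishes on $\g^{(1)}$.
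\item $\g=\s_0$ for a model $S$, and $\g^{(1)}$ consists of the maps $(x,y)\mapsto[[\theta,x],y]$ with $\theta\in\s_1$.
\end{enumerate}
\end{theorem}

In the second case the trace is an isomorphism $\g^{(1)}\to V^*$, since $\tr_V[\theta,x]$ is a nonzero multiple of the Killing pairing. We denote its inverse by $\Phi$.

\section{Irreducible $G$-structures}

Our main result is the following.

\begin{theorem}\label{main}
Let $M$ be a compact K\"ahler manifold with an irreducible $G$-structure, $G\neq\GL(V)$. Then $M$ admits a K\"ahler--Einstein metric, and the structure is parallel for every such metric. Moreover, one of the following holds:
\begin{enumerate}
\item $c_1(M)=0$ in real cohomology;
\item $\g=\s_0$ for a model $S$, and $M\cong S$;
\item $\g=\s_0$ for a model $S$, and the universal cover of $M$ is the bounded symmetric domain dual to $S$.
\end{enumerate}
If $\g=\s_0$ and $c_1(M)=0$, then $M$ is a finite \'etale quotient of a torus.
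\end{theorem}

The first step is a common form of Istrati's argument and of the Chern class computations of Kobayashi and Ochiai. We regard the curvature $\Theta$ of a K\"ahler metric as a $\bar\partial$-closed $(0,1)$-form with values in $S^2\Omega\otimes T$. Its trace represents a nonzero multiple of $c_1(M)$ in $H^1(M,\Omega)$.

\begin{lemma}\label{atiyah}
Let $M$ be a compact K\"ahler manifold with a $G$-structure, $G$ reductive. If the trace vanishes on $\g^{(1)}$, then $c_1(M)=0$. If $\g=\s_0$, then $[\Theta]=\Phi([\tr\Theta])$ in $H^1(M,S^2\Omega\otimes T)$.
\end{lemma}

\begin{proof}
By complete reducibility there is a $G$-equivariant projection $p$ of $V^*\otimes\End V$ onto $S^2V^*\otimes V$ that maps $V^*\otimes\g$ into $\g^{(1)}$. It defines a holomorphic bundle map. Let $\Theta'$ be the $(1,1)$-part of the curvature of a smooth $G$-connection of type $(1,0)$. Then $\Theta-\Theta'$ is $\bar\partial$-exact, so $\Theta=p\Theta$ is cohomologous to $p\Theta'$. This last form takes values in the bundle associated with $\g^{(1)}$, which gives both claims.
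\end{proof}

When $K_M$ is nef, we write $\alpha=2\pi c_1(K_M)$. The \emph{numerical dimension} $\nu$ is the largest $j$ such that $\alpha^j[\omega_0]^{n-j}>0$, where $\omega_0$ is any K\"ahler form. Thus $\nu=0$ exactly when $\alpha=0$. The next proposition is the core of the paper, and Sections 3 and 4 are devoted to it.

\begin{proposition}\label{key}
Let $M$ be a compact K\"ahler manifold with a $G$-structure, where $G$ is connected and $\g=\s_0$ for a model $S$. If $K_M$ is nef, then $\nu=0$ or $\nu=n$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{main}]
If $\g$ is not of the form $\s_0$, then $c_1(M)=0$ by Theorem \ref{KN} and Lemma \ref{atiyah}. Yau's theorem and Bochner's principle finish the proof in this case.

Let $\g=\s_0$, and let $M'\to M$ be a finite \'etale cover on which the structure group becomes connected. Suppose first that $M$, and hence $M'$, contains a rational curve. The structure on $M'$ underlies a canonical holomorphic Cartan geometry modelled on $S=\mathrm{Aut}^0(S)/P$; see \cite[\S3.1]{CS}. By \cite[Theorem 2]{BM}, a Cartan geometry on a compact K\"ahler manifold containing a rational curve makes it a fibre bundle with fibre $P'/P$, for a subgroup $P'\supset P$ of larger dimension. As $P$ is maximal, $M'\cong S$. Then $M$ is Fano, hence simply connected, and $M\cong S$.

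Suppose now that $M$ contains no rational curve. A compact K\"ahler manifold whose canonical bundle is not nef contains a rational curve. This is Mori's theorem in the projective case, and in general it is the combination of \cite{CH} and \cite[Theorem 1.1]{Ou}. So $K_M$ is nef, and Proposition \ref{key} applied to $M'$ gives $\nu\in\{0,n\}$. If $\nu=0$, Yau's theorem gives Ricci-flat metrics. If $\nu=n$, then $K_M$ is big, so $M$ is projective. Since there is no rational curve, $K_M$ is ample by the base-point-free and cone theorems, and the Aubin--Yau theorem applies.

In all cases $M$ has a K\"ahler--Einstein metric, and by Bochner's principle the structure is parallel for any such metric. The curvature then takes values in $\g^{(1)}$, so $\Theta=\Phi(\tr\Theta)$ pointwise. If $c_1(M)=0$, the metric is flat, and Bieberbach's theorem applies. If $K_M$ is ample, $\Theta$ is parallel because $\Phi$ and the Ricci tensor are. The metric is thus locally symmetric with negative Ricci curvature, and its complexified holonomy algebra is $[\s_1,\s_{-1}]=\s_0$. Hence the universal cover is the dual of $S$.
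\end{proof}

\section{The numerical dimension}

In this section and the next, $M$ is as in Proposition \ref{key}. Fix a K\"ahler form $\omega_0$. Since $K_M$ is nef, the K\"ahler--Ricci flow $\partial_t\omega_t=-\Ric(\omega_t)$ exists for all $t\geq0$ \cite{TZ}, and $[\omega_t]=[\omega_0]+t\alpha$. We write $g_t$ for the metric and $\Delta=\tr_{\omega_t}\ddb$. Norms are taken with respect to $g_t$ unless we say otherwise. The letter $C$ denotes positive constants independent of $t$, and $\asymp$ means equality up to such factors. The numbers $\alpha^j[\omega_0]^{n-j}$ are positive for $j\le\nu$ and zero for $j>\nu$, so
\begin{equation}\label{vol}
\int_M\omega_t^p\wedge\omega_0^{n-p}\asymp t^{\min(p,\nu)}\qquad(t\geq1,\ 0\le p\le n).
\end{equation}

\begin{lemma}\label{heat}
Let $\sigma$ be a holomorphic section of $E=T^{\otimes a}\otimes\Omega^{\otimes b}\otimes L$, where $L$ is a rational power of $K_M$. For the metrics induced by $g_t$,
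\[(\partial_t-\Delta)|\sigma|^2=-|\nabla\sigma|^2.\]
In particular $|\sigma|\leq C$ on $M\times[0,\infty)$.
\end{lemma}

\begin{proof}
Let $\mathcal K$ be the mean curvature of $E$, which is the endomorphism induced by the Ricci endomorphism of $T$. Bochner's formula reads $\Delta|\sigma|^2=|\nabla\sigma|^2-\langle\mathcal K\sigma,\sigma\rangle$, and the flow equation gives $\partial_t|\sigma|^2=-\langle\mathcal K\sigma,\sigma\rangle$. The bound follows from the maximum principle.
\end{proof}

Let $W\subset H^1(M,\Omega)$ be the span of $\alpha$ and $[\omega_0]$. We write $\cup$ for the product with values in the cohomology of the tensor powers of $\Omega$.

\begin{lemma}\label{skew}
For $\beta_1,\dots,\beta_p\in W$, the class $\beta_1\cup\dots\cup\beta_p\in H^p(M,\Omega^{\otimes p})$ lies in the direct summand $H^p(M,\Lambda^p\Omega)$.
\end{lemma}

\begin{proof}
It is enough to treat $p=2$, since adjacent transpositions of the tensor factors then act by $-1$. The class $\beta\cup\beta$ is always skew, because $(0,1)$-forms anticommute. It remains to show that the symmetric part of $\alpha\cup[\omega_0]$ vanishes.

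Define $\mathcal C:V^*\otimes V^*\to S^2V^*$ by $\mathcal C(\theta\otimes\theta')=\theta'\circ\Phi(\theta)$. By invariance of the Killing form, $\mathcal C$ is symmetric in $\theta$ and $\theta'$. Up to a nonzero factor, the induced endomorphism of $S^2V^*$ is the curvature operator of $S$ on symmetric tensors. Calabi--Vesentini \cite{CV} and Borel \cite{Bo} computed its eigenvalues: there is one positive and one negative eigenvalue, and no other. So it is invertible.

Let $\Theta$ be the curvature of $\omega_0$. Contracting $\Theta$ with $\omega_0$ gives the $S^2\Omega$-valued $(0,2)$-form with components $\sum_{j,l}\Theta_{i\bar jk\bar l}\,d\bar z^j\wedge d\bar z^l$. This is zero by the K\"ahler symmetries. By Lemma \ref{atiyah}, $\mathcal C(\alpha\cup[\omega_0])=0$, and the claim follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{key} when $S$ is not a quadric of odd dimension]
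Let
\[\mathcal A^p=(\Lambda^pV^*\otimes\Lambda^pV)^G=\End_G(\Lambda^pV^*).\]
With the exterior product, $\bigoplus\mathcal A^p$ is the algebra of invariant forms on $S$. So $\mathcal A^p\cong H^{2p}(S,\CC)$, and the identity $I\in\mathcal A^1$ is a multiple of the K\"ahler class.

The Euler characteristic of $S$ exceeds $n+1$. Indeed, it equals $\binom{a+b}{a}$ for the Grassmannian of dimension $ab$, $2^r$ for the Lagrangian Grassmannian and the spinor variety of dimension $r(r+1)/2$ (where $r\ge3$), $n+2$ for an even quadric, and $27$ and $56$ for the exceptional models of dimensions $16$ and $27$. Hence $S$ has a nonzero real primitive class $\tau\in\mathcal A^k$ for some $1\leq k\leq n/2$. Put $d=n-2k$. By primitivity and the Hodge--Riemann relations on $S$,
\[\tau\wedge I^{d+1}=0,\qquad\tau\wedge\tau\wedge I^d\neq0.\]

An element of $\mathcal A^p$ defines a holomorphic endomorphism of $\Lambda^p\Omega$, and so acts on $H^{p,p}(M)$. For $\tau_1\in\mathcal A^p$ and $\tau_2\in\mathcal A^r$, the restriction to $\Lambda^{p+r}\Omega$ of the map
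\[\Lambda^p\Omega\otimes\Lambda^r\Omega\to\Lambda^{p+r}\Omega,\qquad x\otimes y\mapsto\tau_1x\wedge\tau_2y,\]
is a universal nonzero multiple of $\tau_1\wedge\tau_2$. Also $I^r$ is a nonzero multiple of the identity. Lemma \ref{skew} therefore gives, for all $\beta_i\in W$ and a fixed $c\neq0$,
\begin{gather}
\tau(\beta_1\cdots\beta_k)\,\beta_{k+1}\cdots\beta_{n-k+1}=0,\label{prim}\\
\tau(\beta_1\cdots\beta_k)\,\tau(\beta_{k+1}\cdots\beta_{2k})\,\beta_{2k+1}\cdots\beta_n=c\,\beta_1\cdots\beta_n.\label{pair}
\end{gather}

Let $\mathcal P\subset H^{k,k}(M)$ be the space of classes killed by every product of $d+1$ elements of $W$. It is stable under complex conjugation. By \eqref{prim} it contains $\xi_t=\tau([\omega_t]^k)$ for all $t\geq0$. Consider on $\mathcal P$ the Hermitian forms
\[H_i(\xi,\eta)=(-1)^k\int_M\xi\,\bar\eta\,[\omega_t]^i[\omega_0]^{d-i},\qquad0\leq i\leq d.\]
The mixed Hodge--Riemann relations \cite[Theorem A]{DN} state that, for K\"ahler classes $\beta_0,\dots,\beta_d$, the form $(-1)^k\int\xi\bar\eta\,\beta_1\cdots\beta_d$ is positive definite on the classes in $H^{k,k}(M)$ killed by $\beta_0\cdots\beta_d$. So each $H_i$ is positive definite. Moreover $H_i\leq H_{i+1}$, because $[\omega_t]-[\omega_0]=t\alpha$ is a limit of K\"ahler classes in $W$.

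The class $\xi_t$ is primitive for $\omega_t$. Thus $H_d(\xi_t,\xi_t)$ is a universal multiple of the squared $L^2$-norm of its $g_t$-harmonic representative. It is also represented by the $\bar\partial$-closed form $\tau(\omega_t^k)$, whose pointwise norm is bounded by Lemma \ref{heat}. Since harmonic forms minimize the norm, for $t\ge1$ we get
\[H_i(\xi_t,\xi_t)\leq H_d(\xi_t,\xi_t)\leq C\int_M\omega_t^n\leq Ct^\nu.\]
Clearly $H_i(\bar\xi_0,\bar\xi_0)\leq Ct^i$. With $p=k+i$, equations \eqref{pair} and \eqref{vol} give $|H_i(\xi_t,\bar\xi_0)|\asymp t^{\min(p,\nu)}$. Applying the Cauchy--Schwarz inequality and letting $t\to\infty$, we find $2\min(p,\nu)\leq\nu+p-k$. In other words,
\[|p-\nu|\geq k\quad\text{for all integers }p\text{ with }k\leq p\leq n-k.\]
If $0<\nu<n$, the point of $[k,n-k]$ closest to $\nu$ violates this inequality.
\end{proof}

\section{Conformal structures in odd dimension}

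Now let $S=Q_n$ with $n=2m+1\geq3$. The structure is given by a nondegenerate $q\in H^0(M,S^2\Omega\otimes L)$, and $\det q$ identifies $L^n$ with $K_M^{-2}$. In this case
\[\Phi(\theta)(x,y)=\tfrac1n\big(\theta(x)y+\theta(y)x-q(x,y)\,q^{-1}\theta\big).\]

Normalize $\mu=\omega_0^n$ to have mass one, and put $\chi=-\Ric(\omega_0)$. Write
\[\omega_t=\omega_0+t\chi+\ddb\varphi_t,\qquad\partial_t\varphi_t=u_t=\log(\omega_t^n/\mu),\qquad\varphi_0=0.\]
For $t\geq1$ set
\[v_t=u_t-\nu\log t,\qquad\rho_t=\varphi_t/t-\nu\log t.\]
Then $\omega_t/t=\chi+\omega_0/t+\ddb\rho_t$, and $\int e^{v_t}\mu\asymp1$. The function $R=\tr_{\omega_t}\Ric(\omega_t)=-\partial_tu_t$ satisfies $(\partial_t-\Delta)R\geq R^2/n$, so $R\geq-n/t$.

The first two parts of the next lemma are standard estimates for the flow; compare \cite{GPSS}.

\begin{lemma}\label{est}
For $t\ge1$ the following hold.
\begin{enumerate}
\item $v_t\leq\rho_t+n\leq C$ and $\sup\rho_t\geq-C$.
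\item $v_t\geq2\psi-C$ for every $\chi$-plurisubharmonic function $\psi\leq0$.
\item Along some sequence $t=t_j\to\infty$,
\[\int_M\big(|\nabla q|^2+|\partial(v_t-\rho_t)|^2\big)e^{2v_t}\mu\leq C/t.\]
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Jensen's inequality gives $\int u_t\,\mu\leq\nu\log(1+t)+C$ for $t\geq0$. Integrating in time, $\int\rho_t\,\mu\leq C$. Since $\rho_t$ is $C\omega_0$-plurisubharmonic, $\rho_t\leq C$. The function $F=tu_t-\varphi_t-nt$ vanishes at $t=0$ and satisfies
\begin{equation}\label{F}
\partial_tF=-tR-n,\qquad\Delta F=-tR-n+\tr_{\omega_t}\omega_0.
\end{equation}
By the maximum principle $F\leq0$, that is, $w:=v_t-\rho_t-n=F/t\leq0$. The lower bound for $\sup\rho_t$ follows from $\int e^{v_t}\mu\asymp1$.

(2) We use the uniform estimate in nef classes of Boucksom--Eyssidieux--Guedj--Zeriahi and Fu--Guo--Song, as stated in \cite[Theorem 1]{GPTW}. Let $0<\varepsilon\leq1$, and let $\chi+\varepsilon\omega_0+\ddb\rho$ be a K\"ahler form whose volume form, normalized to mass one, is at most $A\mu$. The estimate says that $\rho-\sup\rho\geq\psi-C(A)$ for every $(\chi+\varepsilon\omega_0)$-plurisubharmonic $\psi\leq0$, with $C(A)$ independent of $\varepsilon$. By (1), it gives $\rho_t\geq\psi-C$.

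Since $\partial_tu_t\leq n/t$, we have $\varphi_{2t}-\varphi_t\leq t(u_t+n\log2)$. Hence $v_t\geq2\rho_{2t}-\rho_t-C\geq2\psi-C$.

(3) By \eqref{F}, $-\Delta w\leq R+n/t$, and the right side is nonnegative. Also $\int R\,\omega_t^n\leq0$, because $\alpha$ is nef. Thus
\[\int e^w|\partial w|^2\omega_t^n=-\int e^w\Delta w\,\omega_t^n\leq\int(R+n/t)\,\omega_t^n\leq Ct^{\nu-1}.\]
As $e^{v_t}\leq Ce^w$, this bounds the second term for every $t$. Next, Lemma \ref{heat} gives
\[\frac d{dt}\int|q|^2\omega_t^n=-\int\big(|\nabla q|^2+R|q|^2\big)\omega_t^n\leq-\int|\nabla q|^2\omega_t^n+Ct^{\nu-1}.\]
Integrating over $[j,2j]$, we find $t_j\in[j,2j]$ with $\int|\nabla q|^2\omega_{t_j}^n\leq Ct_j^{\nu-1}$. As $v_t\leq C$, this bounds the first term.
\end{proof}

Let $h_0$ be the metric induced on $L$ by $g_0$. The one induced by $g_t$ is $e^{2u_t/n}h_0$. For a real function $f$, let $\nabla^f$ be the torsion-free connection of type $(1,0)$ on $T$ that makes $q$ parallel when $L$ carries the Chern connection of $e^{2f/n}h_0$. In a local trivialization of $L$, the form $q$ is a holomorphic metric with a holomorphic Levi-Civita connection $D$, and
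\begin{equation}\label{weyl}
\nabla^f=D+\Phi\big(\partial(f-f_0)\big)
\end{equation}
for a smooth local function $f_0$ independent of $f$. This formula also defines $\nabla^f$, with integrable coefficients, when $f\in W^{1,1}$.

\begin{proof}[Proof of Proposition \ref{key} when $S$ is a quadric of odd dimension]
Assume that $0<\nu<n$.

\smallskip
\emph{Step 1: the eigenvalues of the metric.} Let $\lambda_1\geq\dots\geq\lambda_n$ be the eigenvalues of $g_t$ with respect to $g_0$. By Lemma \ref{heat}, the isomorphism $q:T\to\Omega\otimes L$ and its inverse are bounded uniformly in $t$. The min-max principle gives
\[\lambda_i\lambda_{n+1-i}\asymp e^{2u_t/n}\leq Ct^{2\nu/n}.\]
Moreover $\lambda_1\cdots\lambda_p\,\mu\asymp\omega_t^p\wedge\omega_0^{n-p}$. Since $\lambda_{m+1}\leq Ct^{\nu/n}$, equation \eqref{vol} yields
\[\min(m+1,\nu)\leq\min(m,\nu)+\nu/n.\]
As $\nu<n$, this forces $\nu\leq m$, so $2\nu<n$. Next,
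\[\lambda_1e^{u_t}=(\lambda_1\lambda_n)\,\lambda_1\cdots\lambda_{n-1}\leq Ct^{2\nu/n}\lambda_1\cdots\lambda_{n-1}.\]
Using \eqref{vol} again, and $\nu\geq1$, we obtain
\begin{equation}\label{small}
\int_M\lambda_1e^{v_t}\mu\leq Ct^{2\nu/n}=o(t),\qquad\text{whereas}\qquad\int_M\lambda_1\,\mu\asymp t.
\end{equation}
We will reach a contradiction by showing that $v_t$ is bounded below.

\smallskip
\emph{Step 2: a parallel limit.} Write $g_j,\rho_j$ for $g_{t_j},\rho_{t_j}$. By Lemma \ref{est}(1) and the compactness of quasi-plurisubharmonic functions, a subsequence of $\rho_j$ converges in $W^{1,1}$ to a $\chi$-plurisubharmonic function $\psi$. By Lemma \ref{est}(2),
\begin{equation}\label{low}
e^{2\psi}\leq Ce^{v_t}\qquad(t\ge1).
\end{equation}

Let $\nabla$ be the Levi-Civita connection of $g_j$, and let $t=t_j$. The tensor $B=\nabla^{u_t}-\nabla$ is symmetric, so
\[2q(B(x,y),z)=(\nabla_xq)(y,z)+(\nabla_yq)(x,z)-(\nabla_zq)(x,y).\]
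Since $q$ and $q^{-1}$ are bounded, the tensor $B_j=\nabla^{\rho_j}-\nabla=B-\Phi(\partial(v_t-\rho_t))$ satisfies
\[|B_j|\leq C\big(|\nabla q|+|\partial(v_t-\rho_t)|\big).\]
Put $\delta_j=\lambda_1^{1/2}|B_j|$. If $\xi$ is a $\nabla^{\rho_j}$-parallel field along a path parametrized by $g_0$-arclength $s$, then
\begin{equation}\label{transport}
\Big|\frac d{ds}\log g_j(\xi,\xi)\Big|\leq C\delta_j.
\end{equation}
By \eqref{low}, the Cauchy--Schwarz inequality, Lemma \ref{est}(3) and \eqref{small},
\[\int\delta_je^{3\psi}\mu\leq C\Big(\int|B_j|^2e^{2v_t}\mu\Big)^{1/2}\Big(\int\lambda_1e^{v_t}\mu\Big)^{1/2}\leq Ct_j^{\nu/n-1/2}\longrightarrow0.\]

We now argue along almost every path, in the manner of Fuglede \cite{F}. For the rest of the proof, norms and lengths refer to $g_0$. Pass to a subsequence such that
\[\Psi=|\psi|+|d\psi|+\sum_j\big(|\rho_j-\psi|+|d\rho_j-d\psi|+\delta_je^{3\psi}\big)\]
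is integrable on $M$. Here we use the representative $\psi=\limsup\rho_j$ and a Borel representative of $d\psi$. Call a piecewise immersed compact path \emph{good} if $\Psi$ is integrable along it. By Fubini's theorem, almost every member of a smooth family of paths is good, provided that the evaluation map is a submersion.

Along a good path, $\rho_j\to\psi$ in $W^{1,1}$, hence uniformly. So $\psi$ is absolutely continuous and bounded there, and therefore $\int\delta_j\,ds\to0$. By \eqref{weyl}, the coefficients of $\nabla^{\rho_j}$ converge to those of $\nabla^\psi$ in $L^1$ along the path. The parallel transports then converge as well.

In a convex chart, almost every pair of points is joined by a good segment. As $M$ is connected, there is a point $x_0$ such that the set $M_0$ of points joined to $x_0$ by a good path has full measure. Let $c_j=\tr_{g_0}g_j(x_0)$, and pass to a subsequence such that $g_j(x_0)/c_j$ converges. By \eqref{transport}, $g_j/c_j$ converges at every point of $M_0$. The limit $\gamma$ is a nonzero semipositive Hermitian form, and it is $\nabla^\psi$-parallel along every good path that meets $M_0$.

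Along such paths, the derivative of $\log\tr_{g_0}\gamma$ is bounded by $C(1+|d\psi|)$. Integrating this bound over all segments of a chart shows that $\log\tr_{g_0}\gamma$ is integrable. Hence
\[\kappa:=\log\tr_{g_0}\gamma-2\psi/n\in L^1(M).\]

\smallskip
\emph{Step 3: $\kappa$ is essentially bounded above.} The claim is local. Trivialize $L$, and use a holomorphic $q$-orthonormal frame to identify each tangent space with $\CC^n$. The nonzero null vectors then form a fixed cone $N\subset\CC^n\setminus\{0\}$.

Consider a real geodesic of $D$ whose velocity $\zeta\in T$ is null. By \eqref{weyl},
\[\nabla^\psi_\zeta\zeta=\tfrac2n\,\partial(\psi-f_0)(\zeta)\,\zeta.\]
So if the geodesic is good and meets $M_0$, the function $e^{-2(\psi-f_0)/n}\gamma(\zeta,\zeta)$ is constant along it.

Choose relatively compact open sets $N_1,N_2\subset N$ such that no vector of $\overline N_1$ is proportional to a vector of $\overline N_2$. Give each of them its normalized Euclidean volume. For small fixed $\varepsilon>0$, put $E_\xi(x)=\exp^D_x(\varepsilon\xi)$. Each $E_\xi$ is a local diffeomorphism. Writing $\hat\gamma=\gamma/\tr_{g_0}\gamma$, we get for almost all $x$ and almost all $\xi\in N_1\cup N_2$
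\[\kappa(x)+\log\hat\gamma_x(\xi,\xi)\leq\kappa(E_\xi x)+C.\]

We have $\hat\gamma_x(\xi,\xi)\geq C^{-1}|\ell(\xi)|^2$ for some linear form $\ell$ of norm one. Since $n\geq3$, the cone $N$ is a connected complex manifold that spans $\CC^n$, so no such $\ell$ vanishes on an open subset of $N$. By compactness of the unit sphere, $\int_{N_i}\log|\ell|\geq-C$ uniformly in $\ell$. Hence $\kappa(x)\leq C+\int_{N_i}\kappa(E_\xi x)\,d\xi$ for almost all $x$ and for $i=1,2$. Using this twice,
\[\kappa(x)\leq C+\int_{N_1}\int_{N_2}\kappa(E_\eta E_\xi x)\,d\eta\,d\xi.\]

The map $(\xi,\eta)\mapsto\xi+\eta$ is a submersion near $\overline N_1\times\overline N_2$, because the tangent hyperplanes $\xi^\perp$ and $\eta^\perp$ of $N$ are distinct. In coordinates, $E_\eta E_\xi x=x+\varepsilon(\xi+\eta)+O(\varepsilon^2)$ in $C^1$, where $\xi+\eta$ is read in the frame at $x$. For small $\varepsilon$, the map $(\xi,\eta)\mapsto E_\eta E_\xi x$ is therefore a submersion, locally uniformly in $x$, and the image of $d\xi\,d\eta$ has bounded density. It follows that $\kappa(x)\leq C+C\|\kappa\|_{L^1}$ almost everywhere. We have proved that
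\begin{equation}\label{bound}
\gamma\leq Ce^{2\psi/n}g_0\quad\text{almost everywhere.}
\end{equation}

\smallskip
\emph{Step 4: the Hodge index theorem.} By \eqref{bound}, $\gamma$ is bounded. It is absolutely continuous on almost every coordinate line, with derivative $O(1+|d\psi|)$. So $\gamma\in W^{1,1}$, and $\nabla^\psi\gamma=0$ almost everywhere. This equation reads $\partial_i\gamma_{j\bar k}=\Gamma_{ij}^l\gamma_{l\bar k}$ with $\Gamma_{ij}^l=\Gamma_{ji}^l$. Hence the $(1,1)$-form $\omega_\infty$ associated with $\gamma$ is closed.

By \eqref{bound}, H\"older's inequality, \eqref{low} and \eqref{small},
\[\int\frac{\omega_t}t\wedge\omega_\infty\wedge\omega_0^{n-2}\leq C\int e^{2\psi/n}\frac{\lambda_1}t\,\mu\leq C\Big(\int e^{2\psi}\frac{\lambda_1}t\,\mu\Big)^{\frac1n}\Big(\int\frac{\lambda_1}t\,\mu\Big)^{1-\frac1n}\longrightarrow0.\]
Therefore $\alpha\,[\omega_\infty]\,[\omega_0]^{n-2}=0$.

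The intersection form $(x,y)\mapsto xy[\omega_0]^{n-2}$ on $H^{1,1}(M,\RR)$ has exactly one positive direction and is nondegenerate. Both $\alpha$ and $[\omega_\infty]$ have nonnegative square and positive product with $[\omega_0]$. For $[\omega_\infty]$ this holds because $\omega_\infty$ is a nonzero bounded closed semipositive form. Being orthogonal, the two classes are positively proportional.

So $c\,\omega_\infty=\chi+\ddb\psi'$ for some $c>0$ and some $\chi$-plurisubharmonic $\psi'\leq0$. This function has bounded Laplacian, hence is bounded. Lemma \ref{est}(2) now gives $v_t\geq-C$, which contradicts \eqref{small}. This completes the proof of Proposition \ref{key}, and with it that of Theorem \ref{main}.
\end{proof}

\section{Twisted bilinear forms}

A form $b\in H^0(M,\Omega\otimes\Omega\otimes L)$ is \emph{nondegenerate} if it induces an isomorphism $T\cong\Omega\otimes L$. In that case $L^n\cong K_M^{-2}$, so a K\"ahler metric induces a connection on $L$.

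\begin{theorem}\label{bilinear}
Let $M$ be a compact K\"ahler manifold of dimension $n\geq3$ with a nondegenerate holomorphic bilinear form $b$ valued in a line bundle $L$. Then one of the following holds.
\begin{enumerate}
\item Each K\"ahler class contains a unique Ricci-flat metric. For this metric $L$ is flat, $b$ is parallel, and the universal cover is the product of a flat $\CC^l$ and of compact irreducible hyperk\"ahler manifolds. (Either kind of factor may be absent.)
\item The form $b$ is symmetric, and $M$ is $Q_n$ or a quotient of the $n$-dimensional Lie ball. The form is parallel for the locally symmetric metric.
\end{enumerate}
\end{theorem}

\begin{proof}
Define a holomorphic automorphism $a$ of $T$ by $b(y,x)=b(ax,y)$. Then $b(ax,ay)=b(x,y)$, and the characteristic polynomial of $a$ is constant because $M$ is compact. Let $T_-$ be the generalized eigenbundle of $-1$, and let $T_+$ be the sum of the other generalized eigenbundles. The splitting $T=T_+\oplus T_-$ is $b$-orthogonal. Since $b(x,y)\pm b(y,x)=b((1\pm a)x,y)$, the symmetric part of $b$ is nondegenerate on $T_+$ and the skew part is nondegenerate on $T_-$.

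If $T_+=0$, we have a $\mathrm{CSp}$-structure with $n\geq4$, and $c_1(M)=0$ by Theorem \ref{KN} and Lemma \ref{atiyah}.

Suppose that both summands are nonzero. We then have a $G$-structure for the reductive group of maps that preserve $V=V_+\oplus V_-$ and multiply a quadratic form on $V_+$ and a symplectic form on $V_-$ by the same factor. Let $A\in\g^{(1)}$. For $x\in V_\pm$ and $y\in V_\mp$, symmetry gives $A(x,y)\in V_+\cap V_-=0$. Thus $A(x,\cdot)$ vanishes on one summand, so its infinitesimal multiplier, and hence its trace, is zero. Again $c_1(M)=0$ by Lemma \ref{atiyah}.

If $T_-=0$, we have a conformal structure. By Theorem \ref{main}, either $c_1(M)=0$, or $M$ is $Q_n$ or a quotient of the Lie ball. In the latter two cases $b$ is parallel by Bochner's principle. Since the holonomy is irreducible, $a$ is a scalar. As $a$ preserves $b$ and $T_-=0$, this scalar is $1$, and we are in case (2).

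Finally, let $c_1(M)=0$. For the Ricci-flat metric in a given K\"ahler class, $L$ is flat and $b$ is parallel. The restricted holonomy representation is therefore self-dual. This excludes factors with holonomy $\mathrm{SU}(r)$, $r\geq3$, from the Beauville--Bogomolov decomposition \cite{Be} of the universal cover, which gives (1).
\end{proof}

For skew-symmetric $b$, only case (1) occurs and $l$ is even. This is the main theorem of \cite{I}. For symmetric $b$, the last assertion of Theorem \ref{main} gives the following. It answers, for compact K\"ahler manifolds, the question of flatness recalled in \cite{JR2}.

\begin{corollary}
A compact K\"ahler manifold of dimension $n\geq3$ admits a holomorphic conformal structure if and only if it is $Q_n$, a quotient of the Lie ball, or a finite \'etale quotient of a torus by a group preserving a constant conformal structure. Every such structure is flat.
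\end{corollary}

\begin{proof}
The structure is parallel for a flat or locally symmetric metric. In the first case it is constant on a covering torus. In the second case $\g$ is the complexified holonomy algebra, so the structure is locally the standard one of $Q_n$. Conversely, the automorphisms of the Lie ball preserve its standard conformal structure, so all the listed manifolds carry one.
\end{proof}

\section{Final remarks}

\begin{remark}
The hypotheses on $G$ and on the dimension are needed. Every manifold has a $\GL(V)$-structure. The product of an elliptic curve and a curve of genus $2$ has a reducible structure with group $(\CC^*)^2$, hence a conformal structure, but it has no K\"ahler--Einstein metric. This example also shows that Theorem \ref{bilinear} fails for $n=2$.
\end{remark}

\begin{remark}\label{nonK}
The non-K\"ahler case is raised as an open problem in \cite[Remark 4.3]{I}. We show that there even the vanishing of $c_1(M)$ and the flatness of $L$ fail for twisted symplectic forms.

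On $A=(\CC/\ZZ[i])^2$, take $\Sigma=dz_1\wedge dz_2$ and $\Xi=\frac i2dz_1\wedge d\bar z_1$. The class of $\Sigma+\Xi$ lies in $H^2(A,\ZZ[i])$ and has no $(0,2)$-part. So there is a holomorphic principal $\CC/\ZZ[i]$-bundle $p:Y\to A$ with a connection form $\theta$ of type $(1,0)$ such that $d\theta=p^*(\Sigma+\Xi)$. Let $L_Y$ be the pullback of a line bundle with Chern curvature $-2\pi i\,\Xi$. Adding $2\pi i\theta$ to its connection gives a connection $D$ with curvature $2\pi i\,p^*\Sigma$. This has type $(2,0)$, so $D$ is holomorphic. However $c_1(L_Y)\neq0$ in $H^2(Y,\RR)$, because the kernel of $p^*$ on $H^2(A,\RR)$ is spanned by $\operatorname{Re}\Sigma+\Xi$ and $\operatorname{Im}\Sigma$.

The total space of $\Omega_Y\otimes L_Y$ carries a tautological $L_Y$-valued $1$-form $\lambda$. In local coordinates $D\lambda$ is $\sum d\zeta_i\wedge dy_i$ plus terms in $dy_i\wedge dy_j$, so it is holomorphic and nondegenerate. Remove the zero section and divide by the fibrewise dilation of ratio $2$, which doubles $D\lambda$. The quotient $M$ is a compact sixfold with a twisted holomorphic symplectic form. Its line bundle $L$ is the pullback of $L_Y$ tensored with a flat bundle.

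As a smooth manifold, $M$ is the product of a circle and an $S^5$-bundle over $Y$, so $H^2(Y,\RR)$ injects into $H^2(M,\RR)$. Hence $c_1(M)=3c_1(L)\neq0$, and $L$ has no flat connection. Replacing $Y$ by its product with a torus gives examples in every even dimension $\geq6$.
\end{remark}

\end{document}
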